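\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hyp}{\mathrm{H}}

\title{Absolute continuity of the Lyons conductance measures}
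\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Lyons that the conductance measure $\nu_t$, the stationary measure of the overlapping parabolic system $\{\frac{x}{1+x},\frac{x+t}{1+x+t}\}$ with equal weights, is absolutely continuous for every sufficiently small $t>0$. No parameter is excluded, and the density lies in $L^2$. For these $t$ we also show that the Fourier transform decays like $|\xi|^{-1/6}$ up to logarithms. This strengthens, for small $t$, the power Fourier decay obtained by Leclerc, Paukkonen and Sahlsten. The proof is an induction on scales. In place of a spectral gap it uses a weak separation estimate valid for all $t$, which the nonlinearity of the maps converts into smoothness.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of the main results}

It is difficult to decide whether a dynamically defined measure with overlaps has a density, even when the maps contract very weakly. For Bernoulli convolutions and for stationary measures of finitely supported random walks on $\SL_2(\R)$, absolute continuity is known for typical parameters \cite{Solomyak,Shmerkin,SSU,BPS} or under arithmetic hypotheses \cite{Bourgain12,Bourgain14,BISG,Varju,Kittle}. By contrast, for nonlinear systems, power decay of the Fourier transform
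$\widehat\mu(\xi)=\int e^{-i\xi x}\,d\mu(x)$
has been proved without exceptional parameters \cite{BD,ARHW,BS}.

Leclerc, Paukkonen and Sahlsten \cite{LPS} extended power decay to parabolic systems with overlaps. Their leading example is the family of Lyons conductance measures $\nu_t$, and they raise the problem of upgrading their theorem to a proof of the conjecture of Lyons \cite{Lyons} that $\nu_t$ is absolutely continuous for all small $t$. In this paper we prove that conjecture (Theorem~\ref{thm:main}). As a consequence we obtain, for small $t$, a Fourier decay exponent that is explicit and independent of $t$ (Theorem~\ref{thm:decay}).

\subsection{The conjecture of Lyons}

Let $f_u(x)=\frac{x+u}{1+x+u}$, and let $X_1,X_2,\dots$ be independent and uniformly distributed on $\{0,t\}$. The measure $\nu_t$ is the law of the random continued fraction
\[
\lim_{n\to\infty}f_{X_1}\circ\cdots\circ f_{X_n}(0).
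\]
Lyons introduced it as a model for the effective conductance of Galton--Watson trees. He showed that $\nu_t$ is singular above a threshold $t_c\approx0.2689$ \cite{Lyons}. Simon, Solomyak and Urba\'nski \cite{SSU} used transversality to prove absolute continuity for almost every $t\in(0.215,t_c)$; see also \cite{SU,MU}.

\begin{thm}\label{thm:main}
There is $t_0>0$ such that for every $0<t<t_0$ the measure $\nu_t$ is absolutely continuous with a density in $L^2(\R)$. More precisely, for every $A>0$ there is $t_A>0$ such that
\[
\int_\R|\widehat{\nu_t}(\xi)|^2\,\log^A(2+|\xi|)\,d\xi<\infty\qquad\text{for all }0<t<t_A .
\]
\end{thm}

The closest earlier results concern Furstenberg measures, of which $\nu_t$ is an example. Bourgain \cite{Bourgain12,Bourgain14} and Boutonnet, Ioana and Salehi Golsefidy \cite{BISG} obtain densities from a spectral gap at high frequencies. Kittle \cite{Kittle} obtains them from a lower bound on entropy. All of these need a quantitative exponential separation of the matrix products, which is verified for algebraic entries of controlled height. The dimension formula of Hochman and Solomyak \cite{HS} also assumes exponential separation. Theorem~\ref{thm:main} has no such hypothesis.

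The threshold $t_0$ that the proof gives is extremely small. We say nothing about $t_0\le t\le t_c$, and we do not prove that the density is continuous.

\subsection{Explicit power Fourier decay}

By \cite[Theorem 1.3]{LPS}, for each $0<t<1$ we have $|\widehat{\nu_t}(\xi)|\lesssim|\xi|^{-\beta}$ with an unspecified $\beta=\beta(t)>0$ coming from the sum-product theorem. For small $t$ we can say more.

\begin{thm}\label{thm:decay}
For every $0<t<t_0$ there is $C_t>0$ such that
\[
|\widehat{\nu_t}(\xi)|\le C_t\,|\xi|^{-1/6}\log^2|\xi|,\qquad|\xi|\ge2 .
\]
In particular, the Fourier dimension of $\nu_t$ is at least $1/3$.
\end{thm}

Given Theorem~\ref{thm:main}, this follows from the oscillatory integral method of Kaufman \cite{Kaufman}, in the form that Lequen and Sahlsten \cite{LS} used for Patterson--Sullivan measures.

\subsection{Smoothness from weak separation}

We measure the part of $\nu_t$ at frequency $e^s$ by an $L^2$ quantity $N_s$, and we prove $N_s\le s^{-A}$ by induction on $s$. There are four steps.

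\begin{enumerate}
\item While $\nu_t$ is controlled in $L^2$ at coarser scales, stationarity carries bounds on $N_s$ to higher frequencies with bounded loss. Moreover, a set of words of small weight contributes only a small fraction.
\item For every small $t$, products of $m$ of the matrices are spread over exponentially many cubes of side $e^{-m^4}$. At scale $e^{-cm}$ there is no room for this, because the products have norm $e^{O(\sqrt t\,m)}$. So a typical product belongs to a large cluster with mutual distances between $e^{-(1+\eps)u}$ and $e^{-u}$, for some unknown $u$ with $cm\lesssim u\lesssim m^4$.
\item Averaging over such a cluster smooths $\nu_t$ at all frequencies $e^\sigma$ with $\sigma$ in an interval of length about $\eps u$. This is where nonlinearity is used.
\item A block of $m$ letters uses up only $O(\sqrt t\,m)$ of that interval. So each dyadic $m$ provides $\gtrsim t^{-1/2}$ independent attempts at smoothing. Summing over $m$, the probability that every attempt fails is $s^{-c/\sqrt t}$, which is enough.
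\end{enumerate}

Several ingredients have precedents. Adding up the contributions of blocks placed at different depths is the strategy of Varj\'u \cite{Varju} and Kittle \cite{Kittle}. Using many block lengths to avoid separation hypotheses is in the spirit of \cite{BV} and of the recent preprint \cite{OAI} on the dimension of self-similar measures. The separation estimate in step (2) is an elementary special case of the uniform non-amenability and weak Diophantine results of Breuillard \cite{Breuillard}, and its common root argument also appears in \cite{BV}. The factorisation of derivatives into blocks in step (3) follows \cite{BD,LPS}, and the reversal of words is the duality of \cite{BD,LS}. We prove everything we need from these sources. The only non-textbook result we quote is the root separation bound of Mahler \cite{Mahler}.

\subsection*{Organisation of the article}
Section~\ref{sec:prelim} contains notation and distortion bounds. In Section~\ref{sec:scale} we define $N_s$, start the induction and carry out step (1). In Section~\ref{sec:induction} we prove Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:blocks} on smoothing blocks. Section~\ref{sec:clusters} carries out step (3). Section~\ref{sec:nonconc} carries out step (2) and proves Proposition~\ref{prop:blocks}. Theorem~\ref{thm:decay} is proved in Section~\ref{sec:decay}.

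\section{Distortion bounds and stopping times}\label{sec:prelim}

Throughout, $0<t\le1/100$ and $\nu=\nu_t$. The letters $C,c$ denote positive absolute constants, which may change from line to line. We identify a matrix with its M\"obius map and a function $f$ with the measure $f\,dx$. The push-forward of $\mu$ under $g$ is written $g\mu$, and matrices carry the operator norm.

\subsection{Symbolic coding}

Put
\[
U=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad T=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad M_0=U,\qquad M_1=UT.
\]
The matrices $M_0,M_1$ act as $g_0=f_0$ and $g_1=f_t$. Both maps preserve $[0,1]$ and $[0,\sqrt t]$, so $\nu$ is supported in $[0,\sqrt t]$.

For a word $\ba=a_1\dots a_n$ in $\{0,1\}$, let $M_\ba=M_{a_1}\cdots M_{a_n}$, let $g_\ba$ be its M\"obius map, and let $p_\ba=2^{-n}$. For a set $\cE$ of words put
\[
p(\cE)=\sum_{\ba\in\cE}p_\ba,\qquad \nu_\cE=\sum_{\ba\in\cE}p_\ba\,g_\ba\nu .
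\]
If $\cE$ is prefix-free then $\nu_\cE\le\nu$, with equality when $p(\cE)=1$.

Let $(c_\ba,d_\ba)$ be the bottom row of $M_\ba$, and put
\[
q_\ba(x)=c_\ba x+d_\ba,\qquad x_\ba=g_\ba(0),\qquad \zeta_\ba=d_\ba/c_\ba,\qquad D(\ba)=2\log d_\ba .
\]
Then $g_\ba'=q_\ba^{-2}$. We call $D(\ba)$ the \emph{depth} of $\ba$. Appending a letter $a$ gives
\begin{equation}\label{eq:rec}
(c_{\ba a},d_{\ba a})=\big(c_\ba+d_\ba,\ d_\ba+at(c_\ba+d_\ba)\big).
\end{equation}
So appending $0$ does not change the depth, and appending $1$ increases it by at least $t$.

Let $\Sigma^+$ be the set of words ending in $1$, and let $I=[-t/2,2]$. For $\ba\in\Sigma^+$ we have $g_\ba(I)\subset[0,1]$, and \eqref{eq:rec} gives $t\le\zeta_\ba\le2$. Hence $1/2\le q_\ba/d_\ba\le3/t$ on $I$, and for $x\in I$
\begin{equation}\label{eq:dist}
\frac{t^2}{9}e^{-D(\ba)}\le g_\ba'(x)\le4e^{-D(\ba)},\qquad\Big|\frac{g_\ba''(x)}{g_\ba'(x)}\Big|\le\frac4t,\qquad|g_\ba(x)-x_\ba|\le8e^{-D(\ba)}.
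\end{equation}
The cocycle relation $q_{\ba\bb}(x)=q_\ba(g_\bb x)q_\bb(x)$ gives, for $\ba\in\Sigma^+$ or $\ba$ empty,
\begin{equation}\label{eq:add}
0\le D(\ba\bb)-D(\ba)-D(\bb)\le2\log(3/t).
\end{equation}
We also have
\begin{equation}\label{eq:norm}
\|M_\ba\|\le t^{-1/2}e^{2\sqrt t\,|\ba|}\quad\text{for all }\ba,\qquad\|M_\ba\|\le2t^{-1}e^{D(\ba)/2}\quad\text{for }\ba\in\Sigma^+ .
\end{equation}
For the first bound, conjugation by $\mathrm{diag}(t^{-1/4},t^{1/4})$ brings $U$ and $T$ within $\sqrt t$ of $\Id$. For the second, the top row of $M_\ba$ is dominated by the bottom row, and $c_\ba\le d_\ba/t$.

Fix a smooth even probability density $\psi$ supported in $[-1,1]$. For a finite measure $\mu$, let $\mu^{(s)}$ be its convolution with $e^s\psi(e^s\,\cdot)$. If $\lambda\ge0$, $\rho\ge e^{-s}$ and $J$ is an interval of length $\rho$, then Cauchy--Schwarz gives
\begin{equation}\label{eq:coll}
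\lambda\otimes\lambda\{|x-y|\le\rho\}\le6\rho\,\|\lambda^{(s)}\|_2^2,\qquad\lambda(J)\le2\rho^{1/2}\|\lambda^{(s)}\|_2 .
\end{equation}

\subsection{Stopping times}

For $d>0$ let $\cW_d$ be the set of words of depth at least $d$ whose proper prefixes all have depth less than $d$. It is a prefix-free subset of $\Sigma^+$, and $p(\cW_d)=1$. For $\ba\in\Sigma^+$ let $k(\ba)$ be the length of the run of zeros just before the last letter.

\begin{lem}\label{lem:stop}
For $\ba\in\cW_d$ we have $d\le D(\ba)\le d+2\log\big(3(k(\ba)+2)/t\big)$. For all $k\ge0$,
\[
p\{\ba\in\cW_d:k(\ba)\ge k\}\le Ct^{-2}e^{-k/2}.
\]
\end{lem}

\begin{proof}
Write $\ba=\ba'0^k1$, with $\ba'\in\Sigma^+$ or $\ba'$ empty. We have $D(\ba')<d$ and $D(0^k1)\le2\log(k+2)$, so \eqref{eq:add} gives the first claim. It also shows that $D(\ba')$ lies in an interval of length $2\log(3(k+2)/t)$ depending only on $d$ and $k$. An infinite word has at most $Ct^{-2}(k+1)$ such prefixes $\ba'$, because each letter $1$ adds at least $t$ to the depth. So the words with $k(\ba)=k$ have weight at most $Ct^{-2}(k+1)2^{-k}$. Summing over $k$ gives the second claim.
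\end{proof}

The next lemma transfers $L^2$ bounds for $\nu$ to the poles $-\zeta_\ba$.

\begin{lem}\label{lem:dual}
For $d\ge1$ and $\rho\ge e^{-d}$,
\[
\sum_{\ba,\bb\in\cW_d:\ |\zeta_\ba-\zeta_\bb|\le\rho}p_\ba p_\bb\le t^{-C}d^2\rho\,\|\nu^{(d)}\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $\bar\ba$ be $\ba$ written backwards. By \eqref{eq:rec} and induction, $M_{\bar\ba}(1,1)^{\mathsf T}=(d_\ba,c_\ba+d_\ba)^{\mathsf T}$. So for $\ba\in\cW_d$ we have $g_{\bar\ba}(1)=f_0(\zeta_\ba)$ and $q_{\bar\ba}(1)\ge e^{d/2}$. For $y\in[t/2,1]$ it follows that
\[
|f_0(\zeta_\ba)-g_{\bar\ba}(y)|=\frac{1-y}{q_{\bar\ba}(1)q_{\bar\ba}(y)}\le2t^{-1}e^{-d}.
\]
Now $\nu[t/2,1]\ge1/2$, the map $f_0$ is $1$-Lipschitz on $[0,\infty)$, and $\sum_{|\ba|=n}p_\ba g_{\bar\ba}\nu=\nu$ for each $n$. Hence, for fixed lengths $|\ba|$ and $|\bb|$, the sum in the lemma is at most
\[
4\,\nu\otimes\nu\{|x-y|\le5\rho/t\}\le Ct^{-1}\rho\|\nu^{(d)}\|_2^2 .
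\]
A word in $\cW_d$ contains at most $2d/t$ ones. By Hoeffding's inequality, those longer than $\lceil16d/t\rceil$ have total weight at most $e^{-2d}$. Sum over the remaining pairs of lengths, and note that $\|\nu^{(d)}\|_2\ge1/2$.
\end{proof}

\section{Smoothness at a single scale}\label{sec:scale}

\subsection{The seminorms and their propagation}

For a finite signed measure $\mu$ and $s\ge0$ define the seminorm $N_s$ by
\[
N_s(\mu)^2=\int_\R\min\Big(\frac{|\xi|}{e^s},\frac{e^s}{|\xi|}\Big)^2|\widehat\mu(\xi)|^2\,d\xi .
\]
Directly from the definition and Plancherel's theorem,
\begin{equation}\label{eq:N1}
N_s(\mu)\le Ce^{s/2}|\mu|(\R),\qquad N_s(F)\le C\|F\|_2,\qquad N_s(f+h')\le C\big(e^{-s}\|f'\|_2+e^s\|h\|_2\big),
\end{equation}
and
\begin{equation}\label{eq:N2}
\|\mu^{(s')}-\mu^{(s)}\|_2\le CN_s(\mu)\qquad\text{for }s\le s'\le s+1 .
\end{equation}
The last bound in \eqref{eq:N1} has a converse. Let $\Psi(x)=\mathbf 1_{x\ge0}-\int_{-\infty}^x\psi$, and put $f=\mu^{(s)}$ and $h=\mu*\Psi(e^s\,\cdot)$. These functions are supported within distance $e^{-s}$ of the support of $\mu$. Since $|1-\widehat\psi(\xi)|\le C\min(\xi^2,1)$,
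\begin{equation}\label{eq:N3}
\mu=f+h',\qquad e^{-s}\|f'\|_2+e^s\|h\|_2\le CN_s(\mu).
\end{equation}

Suppose that $f,h$ are supported in $I$ and that $g$ is a smooth map on $I$ with $g'>0$. Then $g(f+h')=\tilde f+\tilde h'$, where $\tilde f=(f/g')\circ g^{-1}$ and $\tilde h=h\circ g^{-1}$. A change of variables and the inequality $\|f\|_2\le C\|f'\|_2$ give
\begin{equation}\label{eq:push}
\|\tilde f'\|_2\le C\big(1+\|g''/g'\|_\infty\big)(\inf g')^{-3/2}\|f'\|_2,\qquad\|\tilde h\|_2\le(\sup g')^{1/2}\|h\|_2 .
\end{equation}

\begin{lem}\label{lem:prop}
Let $d\ge0$, $\kappa\ge1$ and $s-d\ge\log(4/t)$. Let $\cE\subset\Sigma^+$ satisfy $|D(\ba)-d|\le\log\kappa$ for all $\ba\in\cE$, and let $\mu_\ba$ be finite signed measures on $[-t/4,3/2]$. Then
\[
N_s\Big(\sum_{\ba\in\cE}p_\ba\,g_\ba\mu_\ba\Big)\le(\kappa/t)^C\,\|\nu_\cE^{(d)}\|_2\,\max_{\ba\in\cE}N_{s-d}(\mu_\ba).
\]
\end{lem}

\begin{proof}
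The set $\cE$ is finite, since the depth bounds both the number of ones and the runs of zeros. Decompose each $\mu_\ba$ by \eqref{eq:N3} at scale $s-d$. By \eqref{eq:dist} and \eqref{eq:push} we get $g_\ba\mu_\ba=\tilde f_\ba+\tilde h_\ba'$, where both functions are supported in $g_\ba(I)$ and
\[
e^{-s}\|\tilde f_\ba'\|_2+e^s\|\tilde h_\ba\|_2\le(\kappa/t)^Ce^{d/2}N_{s-d}(\mu_\ba).
\]
The intervals $g_\ba(I)$ have length at most $16\kappa e^{-d}$ and carry the measures $g_\ba\nu$. So for any functions $F_\ba$ supported in $g_\ba(I)$, \eqref{eq:coll} gives
\[
\Big\|\sum_\ba p_\ba F_\ba\Big\|_2^2\le\max_\ba\|F_\ba\|_2^2\sum_{g_\ba(I)\cap g_\bb(I)\ne\emptyset}p_\ba p_\bb\le C\kappa e^{-d}\|\nu_\cE^{(d)}\|_2^2\max_\ba\|F_\ba\|_2^2 .
\]
Apply this to $\tilde f_\ba'$ and to $\tilde h_\ba$, and use \eqref{eq:N1}.
\end{proof}

\subsection{An initial Fourier bound}

\begin{lem}\label{lem:base}
Let $K$ be a positive integer. If $t$ is small enough in terms of $K$, then $|\widehat\nu(\xi)|\le t^K$ for all $|\xi|\ge t^{-2}$.
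\end{lem}

\begin{proof}
On $[0,\sqrt t]$ we have $g_a(x)\ge(x+at)/(1+2\sqrt t)$. So if at least a quarter of the first $\lfloor t^{-1/2}\rfloor$ letters of a sequence are ones, the point it codes is at least $\sqrt t/40$. By Hoeffding's inequality, $\nu[0,\sqrt t/40)\le e^{-c/\sqrt t}$.

Stop each infinite word at its first prefix $\ba$ with $|\xi|\,t\,g_\ba'(\sqrt t)\le1/1600$. Appending a letter multiplies $g_\ba'(\sqrt t)$ by at least $1/2$, so the stopped words also satisfy $|\xi|\,t\,g_\ba'(\sqrt t)\ge1/3200$. Let $R=t^{-1/10}$ and $n=\lceil R\rceil$. By stationarity it is enough to show that
\begin{equation}\label{eq:baseavg}
\Big|2^{-n}\sum_{\bb\in\{0,1\}^n}e^{-i\xi g_\ba(g_\bb(x))}\Big|\le t^K/2
\end{equation}
for each stopped word $\ba$ and each $x\in[\sqrt t/40,\sqrt t]$. For such $\ba$ and $x$, the number $\alpha=\xi tg_\ba'(x)$ satisfies $1/3200\le|\alpha|\le1$.

For $z\in\mathbb C^n$ with all $|z_i|\le R$, put $G(z)=f_{z_1t}\circ\cdots\circ f_{z_nt}(x)$. Since $f_u(y)=y+u-(y+u)^2/(1+y+u)$, induction shows that all intermediate points in this composition are within $Ct^{4/5}$ of $x$. Each quadratic term is therefore $x^2+O(t^{13/10})$, and
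\[
G(z)=x-nx^2+t\sum_iz_i+O(t^{6/5}).
\]
Also $g_\ba(y)-g_\ba(x)=g_\ba'(x)(y-x)q_\ba(x)/q_\ba(y)$, and $|q_\ba(y)/q_\ba(x)-1|\le|y-x|/x$. Hence
\[
\xi g_\ba(G(z))=\beta+\alpha\sum_iz_i+E(z),
\]
where $\beta$ is a real constant, $E$ is holomorphic, and $|E|\le Ct^{1/10}$ on the polydisc of radius $R$.

Let $P$ be the Taylor polynomial of $e^{-iE}$ of total degree $L=10K+10$. By Cauchy's estimates, its coefficients have modulus at most $2$, and $|e^{-iE}-P|\le4R^{-L-1}$ on $\{0,1\}^n$. It has at most $(n+1)^L$ monomials, and each of them omits at least $n-L$ variables. So the left side of \eqref{eq:baseavg} is at most
\[
2(n+1)^L\cos(1/6400)^{n-L}+4R^{-L-1},
\]
which is less than $t^K/2$ for small $t$.
\end{proof}

\subsection{The induction hypothesis}

Fix an integer $A$ larger than a suitable absolute constant, and put
\[
s_*=200A\log(1/t).
\]
\emph{From here to the end of Section~\ref{sec:nonconc}, $t$ is assumed to be sufficiently small in terms of $A$.} The constants $C,c$ do not depend on $A$. For $S\ge s_*$ our induction hypothesis is
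\begin{equation}\tag{$\Hyp_S$}
N_s(\nu)\le t^As^{-A}\qquad\text{for all }s_*\le s\le S .
\end{equation}
Lemma~\ref{lem:base} with $K=300A$ gives $N_{s_*}(\nu)^2\le t^{-6}e^{-2s_*}+Ct^{600A}e^{s_*}$. For $d\le s_*$ it also gives $\|\nu^{(d)}\|_2^2\le Ct^{-2}+Ct^{600A}e^{s_*}$. Thus
\begin{equation}\label{eq:start}
N_{s_*}(\nu)\le t^{199A},\qquad\|\nu^{(d)}\|_2\le Ct^{-1}\quad(0\le d\le s_*).
\end{equation}
In particular $(\Hyp_{s_*})$ holds.

\begin{lem}\label{lem:ui}
Assume $(\Hyp_S)$, and let $0\le d\le S$ and $u\ge s_*$.
\begin{enumerate}
\item[(i)] If $u\le d$, then $\|\nu^{(d)}-\nu^{(u)}\|_2\le Ct^Au^{1-A}$.
\item[(ii)] $\|\nu^{(d)}\|_2\le t^{-2}$.
\item[(iii)] If $0\le\lambda\le\nu$ and $\lambda(\R)\le e^{-2u}$, then $\|\lambda^{(d)}\|_2\le Ct^Au^{1-A}$.
\end{enumerate}
\end{lem}

\begin{proof}
Summing \eqref{eq:N2} gives (i), and (ii) follows from (i) and \eqref{eq:start}. For (iii), note that $e^{-u/2}\le t^Au^{1-A}$. If $d\le u$ then $\|\lambda^{(d)}\|_2^2\le Ce^{-u}$. If $d>u$ then
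\[
\|\lambda^{(d)}\|_2^2\le\int\lambda^{(d)}\nu^{(d)}\le e^{-2u}\|\nu^{(u)}\|_\infty+\|\lambda^{(d)}\|_2\,\|\nu^{(d)}-\nu^{(u)}\|_2 .
\]
Hence $\|\lambda^{(d)}\|_2\le Ce^{-u/2}+\|\nu^{(d)}-\nu^{(u)}\|_2$, and (i) applies.
\end{proof}

\begin{lem}\label{lem:transport}
Assume $(\Hyp_S)$. Let $0<d\le S$ and $s-d\ge s_*$. Let $\cE\subset\cW_d$, and let $\mu$ be a finite measure on $[0,1]$. Then
\[
N_s\Big(\sum_{\ba\in\cE}p_\ba\,g_\ba\mu\Big)\le t^{-C}N_{s-d}(\mu).
\]
If $p(\cE)\le e^{-2s_*}$, the factor $t^{-C}$ can be replaced by $1/2$.
\end{lem}

\begin{proof}
Let $\cE_k=\{\ba\in\cE:k(\ba)=k\}$. By Lemmas~\ref{lem:stop} and \ref{lem:prop}, the left side is at most
\[
N_{s-d}(\mu)\sum_{k\ge0}\big((k+2)/t\big)^C\|\nu_{\cE_k}^{(d)}\|_2 .
\]
For $k\ge8s_*$, Lemma~\ref{lem:stop} gives $p(\cE_k)\le e^{-k/4}$. So $\|\nu_{\cE_k}^{(d)}\|_2\le Ct^A(k/8)^{1-A}$ by Lemma~\ref{lem:ui}(iii). As $A$ is large, these terms sum to at most $t^{A-C}$. There are at most $1/t$ other terms. Each is at most $t^{-C}$ by Lemma~\ref{lem:ui}(ii). If $p(\cE)\le e^{-2s_*}$, each is at most $t^{A-C}$ by Lemma~\ref{lem:ui}(iii).
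\end{proof}

\section{Proof of Theorem \ref{thm:main} by multiscale induction}\label{sec:induction}

Put $\eps=10^{-6}$ and $u_j=(1+\eps)^j$. The following proposition is the main input. Its proof is postponed to Sections~\ref{sec:clusters} and \ref{sec:nonconc}.

\begin{prop}[Smoothing blocks]\label{prop:blocks}
There is an absolute constant $c_1\in(0,1)$ with the following property. Assume $(\Hyp_S)$. Let $m\ge t^{-2}$ be an integer with $4m^4\le S$, and let $\cJ_m=\{j:c_1m\le u_j\le2m^4\}$. Then there are prefix-free sets $\cS_{m,j}\subset\Sigma^+$, for $j\in\cJ_m$, such that
\begin{enumerate}
\item[(a)] $\sum_{j\in\cJ_m}p(\cS_{m,j})\ge1/4$;
\item[(b)] every word in $\cS_{m,j}$ has depth at most $6\sqrt t\,m$;
\item[(c)] $N_\sigma(\nu_{\cS_{m,j}})\le m^{-35A}$ for every $\sigma\in[u_{j+2},u_{j+3}]$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:blocks}]
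We show that $(\Hyp_S)$ implies $(\Hyp_{S+1})$. Let $S<s\le S+1$. If $s\le t^{-100}$, then Lemma~\ref{lem:transport} with $d=s-s_*$ and \eqref{eq:start} give
\[
N_s(\nu)\le t^{199A-C}\le t^{101A}\le t^As^{-A}.
\]
So assume $s>t^{-100}$.

\emph{Step 1: choice of slots.} Let $\cM$ be the set of powers of $2$ in $[s^{1/10},s^{1/5}]$. Proposition~\ref{prop:blocks} applies to each $m\in\cM$, and $\#\cM\ge c\log s$. For each $j$ such that $\cM_j=\{m\in\cM:j\in\cJ_m\}$ is non-empty, choose $m(j)\in\cM_j$ maximising $p(\cS_{m,j})/m$. Since $\sum_{m\in\cM_j}m\le2u_j/c_1$,
\begin{equation}\label{eq:choice}
\sum_{m\in\cM_j}p(\cS_{m,j})\le\frac{2u_j}{c_1m(j)}\,p(\cS_{m(j),j}).
\end{equation}
The open interval $(u_{j+2},u_{j+3})$ has length at least $\eps u_j\ge\eps c_1m(j)$. As $t$ is small, we can place in it at least $\eps u_j/(20\sqrt t\,m(j))$ disjoint closed intervals of length $10\sqrt t\,m(j)$. We call these intervals \emph{slots}. To each of them we attach the length $m(j)$, the set $\cS_{m(j),j}$ and the \emph{weight} $p(\cS_{m(j),j})$.

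All slots lie in $[c_1s^{1/10},4s^{4/5}]\subset[s_*,S]$. By \eqref{eq:choice} and (a), their total weight is at least
\[
\frac{\eps c_1}{40\sqrt t}\sum_{m\in\cM}\sum_{j\in\cJ_m}p(\cS_{m,j})\ge\frac{c\log s}{\sqrt t}.
\]
List the slots from right to left. Cut the list into consecutive groups, each of weight between $3s_*$ and $3s_*+1$, and discard what is left over. Since $s_*=200A\log(1/t)$ and $t$ is small, the number $n$ of groups is at least $5A\log s$. Put $s_0=s$, and let $s_i$ be the leftmost point of the $i$th group. We claim that
\begin{equation}\label{eq:group}
N_{s_{i-1}}(\nu)\le\tfrac12N_{s_i}(\nu)+s^{-3A},\qquad1\le i\le n .
\end{equation}

\emph{Step 2: decomposition by the first success.} Fix $i$. Let the slots of the $i$th group have right endpoints $\sigma_1>\dots>\sigma_R$, attached lengths $m_r$ and attached sets $\cS_r$. Note that $R\le s$. Put $d_r=s_{i-1}-\sigma_r$ and $d_{R+1}=s_{i-1}-s_i$. Then $0<d_r\le S$ and $d_{r+1}\ge d_r+10\sqrt t\,m_r$. Define
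\[
\cT_r=\{\ba\be:\ \ba\in\cW_{d_r},\ k(\ba)\le m_r,\ \be\in\cS_r\}.
\]
By Lemma~\ref{lem:stop}, \eqref{eq:add} and (b), the words in $\cT_r$ have depth at most
\[
d_r+6\sqrt t\,m_r+C\log m_r<d_{r+1}.
\]
So an infinite word has a prefix in $\cT_r$ if and only if its prefix in $\cW_{d_{r+1}}$ does.

Let $\cE_r$ be the set of words in $\cW_{d_r}$ with no prefix in $\cT_1\cup\dots\cup\cT_{r-1}$, and let $\cE_r'=\{\ba\in\cE_r:k(\ba)\le m_r\}$. Up to a null set, the union of the cylinders of $\cE_r$ is partitioned by the cylinders of $\cE_{r+1}$ and the cylinders of the words $\ba\be$ with $\ba\in\cE_r'$ and $\be\in\cS_r$. Therefore
\begin{equation}\label{eq:first}
\nu=\nu_{\cE_{R+1}}+\sum_{r=1}^R\sum_{\ba\in\cE_r'}p_\ba\,g_\ba\nu_{\cS_r}.
\end{equation}
Moreover, by Lemma~\ref{lem:stop},
\[
p(\cE_{r+1})=p(\cE_r)-p(\cE_r')p(\cS_r)\le\big(1-p(\cS_r)\big)p(\cE_r)+Ct^{-2}e^{-m_r/2}.
\]
Hence $p(\cE_{R+1})\le e^{-3s_*}+Cst^{-2}e^{-s^{1/10}/2}\le e^{-2s_*}$.

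Now apply $N_{s_{i-1}}$ to \eqref{eq:first} and use Lemma~\ref{lem:transport}. The first term contributes at most $\frac12N_{s_i}(\nu)$. By (c), the $r$th term of the sum contributes at most
\[
t^{-C}N_{\sigma_r}(\nu_{\cS_r})\le s^{C}s^{-7A/2}.
\]
Since $R\le s$ and $A$ is large, this proves \eqref{eq:group}.

\emph{Step 3: conclusion.} By $(\Hyp_S)$ we have $N_{s_n}(\nu)\le1$. Iterating \eqref{eq:group} gives
\[
N_s(\nu)\le2^{-n}+2s^{-3A}\le3s^{-3A}\le t^As^{-A}.
\]
So $(\Hyp_S)$ holds for every $S$. Consequently
\[
\int_{e^s\le|\xi|\le e^{s+1}}|\widehat\nu(\xi)|^2\,d\xi\le Cs^{-2A}\qquad\text{for all }s\ge s_* .
\]
This proves the integral bound in Theorem~\ref{thm:main} for all large integers $A$, and hence for all $A>0$. In particular $\widehat\nu\in L^2$, so $\nu$ has a density in $L^2$.
\end{proof}

\section{Smoothing by clusters of nearby maps}\label{sec:clusters}

In this section we assume $(\Hyp_S)$. We fix $W\ge1/t$ and put
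\[
d_1=100W,\qquad d=19d_1,\qquad\eta=\exp(-W^{1/10}),
\]
and we assume $d\le S$. Factors $t^{-C}$ are absorbed into $W^C$.

Let $\cW^\circ=\{\ba\in\cW_{d_1}:k(\ba)\le W^2\}$, and let $\cV$ be the set of concatenations of $19$ words from $\cW^\circ$. This set is prefix-free. By Lemma~\ref{lem:stop}, \eqref{eq:add} and \eqref{eq:norm},
\begin{equation}\label{eq:V}
p(\cV)\ge1-e^{-W^2/3},\qquad d\le D(\ba)\le d+C\log W,\qquad\|M_\ba\|^2\le W^Ce^d\quad(\ba\in\cV).
\end{equation}

\subsection{An exponential sum over derivatives}

For a real polynomial $Q$ of degree at most $2$, write $\|Q\|$ for the largest modulus of a coefficient. Put
\[
Q^\ba(y)=q_\ba(y)^2\,Q(g_\ba y),
\]
which is again a polynomial of degree at most $2$.

\begin{lem}\label{lem:osc}
Suppose $\|Q\|\le e^{12W-d}$ and $|Q|\ge e^{W/2-d}$ on $[0,1]$. Then for every $y\in I$,
\[
\Big|\sum_{\ba\in\cV}p_\ba e^{iQ^\ba(y)}\Big|\le e^{-W/3}.
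\]
\end{lem}

\begin{proof}
We first prove a bilinear estimate. If $|\alpha_\ba|,|\beta_\bb|\le1$ and $1\le|\tau|\le e^{d_1/2}$, then
\begin{equation}\label{eq:bilinear}
\Big|\sum_{\ba,\bb\in\cW_{d_1}}p_\ba p_\bb\,\alpha_\ba\beta_\bb\,(\zeta_\ba+x_\bb)^{2i\tau}\Big|\le W^C|\tau|^{-1/2}.
\end{equation}
Indeed, $G(x)=\sum_\ba p_\ba\alpha_\ba(\zeta_\ba+x)^{2i\tau}$ is $4|\tau|/t$-Lipschitz on $I$. By \eqref{eq:dist} and Lemma~\ref{lem:ui}(ii),
\[
\sum_\bb p_\bb|G(x_\bb)|\le\int|G|\,\nu^{(d_1)}\,dx+C|\tau|t^{-1}e^{-d_1}\le t^{-2}\|G\|_{L^2(I)}+Ct^{-1}|\tau|^{-1}.
\]
For $\zeta,\zeta'\in[t,2]$, the derivative of $\log\frac{\zeta+x}{\zeta'+x}$ is monotone on $I$ and has modulus at least $|\zeta-\zeta'|/16$. Van der Corput's first derivative test, Lemma~\ref{lem:dual} and a dyadic summation give
\[
\|G\|_{L^2(I)}^2\le C\sum_{\ba,\ba'}p_\ba p_{\ba'}\min\Big(1,\frac1{|\tau||\zeta_\ba-\zeta_{\ba'}|}\Big)\le W^C|\tau|^{-1}.
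\]
This proves \eqref{eq:bilinear}.

Now write $\ba=\ba_1\cdots\ba_{19}\in\cV$, and put
\[
\Lambda=e^dQ(x_{\ba_1}),\qquad Z=2\sum_{i=1}^{18}\log q_{\ba_i}(x_{\ba_{i+1}})+2\log q_{\ba_{19}}(y)-d .
\]
Then $e^{W/2}\le|\Lambda|\le3e^{12W}$ and $|Z|\le C\log W$. By \eqref{eq:dist}, the point $g_{\ba_i\cdots\ba_{19}}(y)$ is within $8e^{-d_1}$ of $x_{\ba_i}$, and $\log q_{\ba_i}$ is $2/t$-Lipschitz on $I$. The cocycle relation therefore gives
\[
Q^\ba(y)=\Lambda e^Z+O(W^Ce^{12W-d_1}).
\]

Fix $\ba_1,\ba_4,\ba_7,\dots,\ba_{19}$. This fixes $\Lambda$. Let $\varrho$ be the distribution of $Z$ under the weights of the other twelve words, so $\varrho$ has mass at most $1$. Up to a constant, $Z$ is a sum of six terms. They depend respectively on the pairs $(\ba_2,\ba_3),\dots,(\ba_{17},\ba_{18})$, and each has the form
\[
\phi_1(\ba_i)+\phi_2(\ba_{i+1})+2\log(\zeta_{\ba_i}+x_{\ba_{i+1}}).
\]
So \eqref{eq:bilinear} gives $|\widehat\varrho(\tau)|\le W^C|\tau|^{-3}$ for $1\le|\tau|\le e^{d_1/2}$.

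Let $\tilde\varrho=\varrho^{(d_1/4)}$. Since $\widehat\psi$ decays rapidly, the Fourier transform of $\tilde\varrho$ is at most $W^C(1+|\tau|)^{-3}$ for all $\tau$. Hence $\|\tilde\varrho\|_{C^1}\le W^C$, and $\tilde\varrho$ is supported in $|z|\le C\log W$. Replacing $\varrho$ by $\tilde\varrho$ changes $\int e^{i\Lambda e^z}d\varrho(z)$ by at most $W^Ce^{12W-d_1/4}$. Finally, integration by parts gives
\[
\Big|\int e^{i\Lambda e^z}\tilde\varrho(z)\,dz\Big|\le\frac1{|\Lambda|}\int\big|(e^{-z}\tilde\varrho)'\big|\,dz\le W^Ce^{-W/2}.
\]
Summing over the fixed words proves the lemma.
\end{proof}

\subsection{Clusters and a mean square estimate}

For $\gamma_1,\gamma_2\in\SL_2(\R)$ put
\[
Q_{\gamma_1,\gamma_2}(y)=\det\Big(\gamma_1\binom y1,\ \gamma_2\binom y1\Big).
\]
This polynomial is unchanged if both matrices are multiplied on the left by an element of $\SL_2(\R)$. Also $Q_{\gamma_1M_\ba,\gamma_2M_\ba}=Q_{\gamma_1,\gamma_2}^\ba$. If $\gamma=\gamma_2^{-1}\gamma_1$ has entries $\gamma_{kl}$, then
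\begin{equation}\label{eq:Q}
Q_{\gamma_1,\gamma_2}(y)=-\gamma_{21}y^2+(\gamma_{11}-\gamma_{22})y+\gamma_{12},\qquad\gamma(y)=y+\frac{Q_{\gamma_1,\gamma_2}(y)}{\gamma_{21}y+\gamma_{22}}.
\end{equation}

\begin{definition}
A \emph{$(\sigma,\beta)$-cluster} is a finitely supported positive measure $\theta$ on $\SL_2(\R)$, of mass at most $1$, such that
\begin{enumerate}
\item[(i)] $\|\gamma-\Id\|\le e^{\beta-\sigma}$ for all $\gamma$ in the support of $\theta$;
\item[(ii)] the pairs $(\gamma_1,\gamma_2)$ with $\min_{[0,1]}|Q_{\gamma_1,\gamma_2}|<e^{W-\sigma}$ have $\theta\otimes\theta$-measure at most $\eta$.
\end{enumerate}
\end{definition}

We write $\theta\mu=\int\gamma\mu\,d\theta(\gamma)$. Put $\gamma^\ba=M_\ba^{-1}\gamma M_\ba$, and let $\theta^\ba$ be the image of $\theta$ under $\gamma\mapsto\gamma^\ba$. For $\ba\in\cV$ we have \eqref{eq:V} and $q_\ba^2\ge e^d$ on $[0,1]$. Hence
\begin{equation}\label{eq:conj}
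\theta\text{ is a }(\sigma,\beta)\text{-cluster}\quad\Longrightarrow\quad\theta^\ba\text{ is a }(\sigma-d,\ \beta+C\log W)\text{-cluster}.
\end{equation}

\begin{lem}\label{lem:meansq}
If $2d\le\sigma\le S$ and $\theta$ is a $(\sigma,11W)$-cluster, then
\[
\sum_{\ba\in\cV}p_\ba\,N_{\sigma-d}(\theta^\ba\nu)^2\le C\eta .
\]
\end{lem}

\begin{proof}
Put $s=\sigma-d\ge1900W$, and set
\[
w=W/10,\qquad\delta=e^{12W-s},\qquad\ell=e^{-s/2}.
\]
By \eqref{eq:conj}, every $\gamma^\ba$ that occurs is within $\delta$ of $\Id$. Note that $\delta$ is much smaller than $\ell$.

\emph{Step 1: reduction to a band of frequencies.} Let $\nu=f_\pm+h_\pm'$ be the decompositions \eqref{eq:N3} at the scales $s\pm w$. Put $G=h_--h_+$ and $F=G'=f_+-f_-$. Then $\nu=f_-+F+h_+'$. By $(\Hyp_S)$ and Lemma~\ref{lem:ui}(i),
\begin{equation}\label{eq:band}
\begin{gathered}
\|f_-'\|_2\le Ce^{s-w},\qquad\|h_+\|_2\le Ce^{-s-w},\\
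\|G\|_2\le Ce^{w-s},\qquad\|F\|_2\le1,\qquad\|F'\|_2\le Ce^{s+w}.
\end{gathered}
\end{equation}
By \eqref{eq:push} and \eqref{eq:N1}, $N_s(\theta^\ba(f_-+h_+'))\le Ce^{-w}$. Also
\[
N_s(\theta^\ba F)^2\le C\|\theta^\ba F\|_2^2=C\iint\langle\gamma_1^\ba F,\gamma_2^\ba F\rangle\,d\theta(\gamma_1)\,d\theta(\gamma_2).
\]
The exceptional pairs in (ii) contribute at most $C\eta$. Since $e^{-w}\le\eta$, it remains to show that each other pair satisfies
\begin{equation}\label{eq:pair}
\Big|\sum_{\ba\in\cV}p_\ba\langle\gamma_1^\ba F,\gamma_2^\ba F\rangle\Big|\le Ce^{-w}.
\end{equation}

\emph{Step 2: replacing the maps by translations.} Fix such a pair. Let $Q=Q_{\gamma_1,\gamma_2}$ and $\gamma=\gamma_2^{-1}\gamma_1$. Then $\|Q\|\le Ce^{11W-\sigma}$, $|Q|\ge e^{W-\sigma}$ on $[0,1]$, and $\|Q^\ba\|\le C\delta$. A change of variables gives
\[
\langle\gamma_1^\ba F,\gamma_2^\ba F\rangle=\int F(y)F(\gamma^\ba y)\,dy+O(\delta).
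\]
Cover the support of $F$ by non-overlapping intervals $I_l\subset I$ of length $\ell$, and choose $y_l\in I_l$. By \eqref{eq:Q},
\[
\gamma^\ba y=y+Q^\ba(y_l)+O(\delta\ell)\qquad\text{for }y\in I_l .
\]
Removing the error term from the argument of $F$ changes $F(\gamma^\ba y)$ by at most $C\delta\ell\|F'\|_{L^2(I_l^+)}$ in $L^2(I_l)$, where $I_l^+$ is the $\ell$-neighbourhood of $I_l$. We have $\delta\ell\|F'\|_2\le e^{-W}$. Hence
\begin{equation}\label{eq:frozen}
\sum_{\ba\in\cV}p_\ba\langle\gamma_1^\ba F,\gamma_2^\ba F\rangle=\sum_l\int_{I_l}F\cdot(F*\lambda_l)\,dy+O(e^{-W}),
\end{equation}
where $\lambda_l$ is the measure giving mass $p_\ba$ to the point $-Q^\ba(y_l)$, for $\ba\in\cV$. It is supported in $[-\ell,\ell]$.

\emph{Step 3: cancellation.} For $e^{s-2w}\le|\xi|\le e^{s+2w}$, Lemma~\ref{lem:osc} applies to the polynomial $\xi Q$. So for all $\xi\ne0$,
\[
|\widehat{\lambda_l}(\xi)|\le e^{-W/3}+e^{s-2w}|\xi|^{-1}+e^{-s-2w}|\xi| .
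\]
Take smooth cutoffs $\chi_l$ that equal $1$ on $I_l^+$, are supported within $2\ell$ of $I_l$, and satisfy $|\chi_l^{(k)}|\le C\ell^{-k}$ for $k\le2$. On $I_l$ we have $F*\lambda_l=(\chi_lG)'*\lambda_l$. By Plancherel's theorem,
\[
\|F*\lambda_l\|_{L^2(I_l)}\le e^{-W/3}\|(\chi_lG)'\|_2+e^{s-2w}\|\chi_lG\|_2+e^{-s-2w}\|(\chi_lG)''\|_2 .
\]
Square and sum over $l$. Using \eqref{eq:band} and $\ell\ge e^{w-s}$, we get
\[
\sum_l\|F*\lambda_l\|_{L^2(I_l)}^2\le Ce^{-2w}.
\]
Now \eqref{eq:pair} follows from \eqref{eq:frozen} by Cauchy--Schwarz.
\end{proof}

\subsection{Iterating the estimate}

Lemma~\ref{lem:meansq} leaves out a small set of words, and on that set we can only gain a power of $W$. We compensate by iterating a bounded number of times.

\begin{prop}\label{prop:cluster}
If $2\cdot10^6\,W\le\sigma\le\min(S,W^{3/2})$ and $\theta$ is a $(\sigma,10W)$-cluster, then
\[
N_\sigma(\theta\nu)\le W^{-40A}.
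\]
\end{prop}

\begin{proof}
For $0\le i\le1000$ put $\sigma_i=\sigma-id$, so that $\sigma_i\ge2d$. Let $Y_i$ be the supremum of $N_{\sigma_i}(\theta\nu)$ over all $(\sigma_i,10W+iW/1000)$-clusters $\theta$. By \eqref{eq:N1}, \eqref{eq:N3}, \eqref{eq:push} and $(\Hyp_S)$, we have $Y_i\le C$.

Let $i<1000$, and let $\theta$ be one of the clusters defining $Y_i$. We have
\[
\theta\nu=\sum_{\ba\in\cV}p_\ba\,g_\ba(\theta^\ba\nu)+\theta(\nu-\nu_\cV).
\]
By \eqref{eq:N1} and \eqref{eq:V}, the last term has seminorm $N_{\sigma_i}$ at most $Ce^{\sigma/2-W^2/3}\le\eta$. By \eqref{eq:conj}, $N_{\sigma_{i+1}}(\theta^\ba\nu)\le Y_{i+1}$ for every $\ba\in\cV$. Each $\theta^\ba\nu$ is supported in $[-t/4,3/2]$.

Let $\cE=\{\ba\in\cV:N_{\sigma_{i+1}}(\theta^\ba\nu)>\eta^{1/4}\}$. Lemma~\ref{lem:meansq} gives $p(\cE)\le C\eta^{1/2}$. So Lemma~\ref{lem:ui}(iii), with $u=W^{1/10}/5\ge s_*$, gives $\|\nu_\cE^{(d)}\|_2\le CW^{(1-A)/10}$. Apply Lemma~\ref{lem:prop}, with $\kappa=W^C$, separately to $\cV\setminus\cE$ and to $\cE$. As $A$ is large, we obtain
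\[
Y_i\le\eta+W^C\eta^{1/4}+W^{C+(1-A)/10}\,Y_{i+1}\le\eta^{1/5}+W^{-A/20}\,Y_{i+1}.
\]
Hence $Y_0\le2\eta^{1/5}+CW^{-50A}\le W^{-40A}$.
\end{proof}

\section{Non-concentration of matrix products and proof of Proposition \ref{prop:blocks}}\label{sec:nonconc}

\subsection{Exact coincidences at algebraic parameters}

We write $M_\bb(z)$ for the matrix $M_\bb$ with $t$ replaced by $z$.

\begin{lem}\label{lem:kesten}
There is an absolute constant $c_0\in(0,1)$ with the following property. For every algebraic $z\ne0$ and every $m\ge19$, each value of the map $\bb\mapsto M_\bb(z)$ on $\{0,1\}^m$ is taken at most $2^me^{-c_0m}$ times.
\end{lem}

\begin{proof}
Let $K=\mathbb Q(z)$. In the coordinate $y=1/x$ on $\mathbb P^1(K)$ we have $U(y)=y+1$ and $T(y)=1/(y^{-1}+z)$. There are two cases.
\begin{itemize}
\item If $2z$ is an algebraic integer, then $K$ has an archimedean absolute value with $|z|\ge1/2$. Put $\Delta=\{|y|\le4\}$ and $\cJ=\{0,9,18\}$.
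\item Otherwise $K$ has a non-archimedean absolute value with $|2z|>1$. Put $\Delta=\{|y|\le|z|^{-1}\}$ and $\cJ=\{0,1,2\}$.
\end{itemize}
In both cases the three sets $\Delta_j=U^{-j}\Delta$, $j\in\cJ$, are disjoint, and $T_j=U^{-j}TU^j$ maps the complement of $\Delta_j$ into $\Delta_j$.

Let $\pi$ be the left regular representation of $\SL_2(K)$, and let $\phi\in\ell^2(\SL_2(K))$ be a unit vector. Put $\delta_j=\|\pi(T_j)\phi-\phi\|$. Let $\beta$ be the image of the probability measure $|\phi|^2$ under $\gamma\mapsto\gamma(\infty)$. Then
\[
\beta(\Delta_j)\ge\beta(T_j^{-1}\Delta_j)-2\delta_j\ge1-\beta(\Delta_j)-2\delta_j,
\]
so $\beta(\Delta_j)\ge1/2-\delta_j$. Since the $\Delta_j$ are disjoint, $\delta_j\ge1/6$ for some $j\in\cJ$. For this $j$,
\[
\|\pi(U^{19})\phi+\pi(U^{19}T_j)\phi\|^2\le4-1/36 .
\]
Both $U^{19}$ and $U^{19}T_j$ are matrices of words of length $19$. Hence the operator $2^{-19}\sum_{|\bb|=19}\pi(M_\bb(z))$ has norm at most $1-c$. Applying its powers to a point mass shows that each value has probability at most $(1-c)^{\lfloor m/19\rfloor}$.
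\end{proof}

\subsection{Approximate coincidences at arbitrary parameters}

We use Mahler's bound \cite{Mahler}: if $P\in\mathbb Z[X]$ is squarefree, has degree $n\ge2$ and has Mahler measure $M(P)$, then its roots are at mutual distance at least $n^{-(n+2)/2}M(P)^{1-n}$. Recall that $M$ is multiplicative, and that $1\le M(P)\le\|P\|_1$ for non-zero $P\in\mathbb Z[X]$, where $\|P\|_1$ is the sum of the moduli of the coefficients.

\begin{lem}\label{lem:sep}
Let $m\ge t^{-2}$. If the matrices $M_\bb$, for $\bb$ in a set $\mathcal B\subset\{0,1\}^m$, lie in a cube of side $e^{-m^4}$ in $\R^4$, then $\#\mathcal B\le2^me^{-c_0m}$.
\end{lem}

\begin{proof}
The entries of $M_\bb(X)$ are integer polynomials of degree at most $m$, with $\|\cdot\|_1\le3^m$. Consider the non-zero entries $P$ of the differences $M_\bb(X)-M_\bc(X)$, for $\bb,\bc\in\mathcal B$. Each satisfies $|P(t)|\le e^{-m^4}$, so it has a root within $e^{-m^3}$ of $t$.

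Apply Mahler's bound to the squarefree part of $P_1P_2$, for two such polynomials $P_1,P_2$. It shows that distinct roots of $P_1P_2$ are at least $e^{-Cm^2}>2e^{-m^3}$ apart. So all the polynomials $P$ have a common root $z$ within $e^{-m^3}$ of $t$. We have $z\ne0$, since $t>e^{-m^3}$. If there are no such polynomials, take $z=1$. In either case $M_\bb(z)$ is the same for all $\bb\in\mathcal B$, and Lemma~\ref{lem:kesten} applies.
\end{proof}

Put $c_1=c_0/100$, and fix $m\ge t^{-2}$. For each $j$, partition $\R^4$ into dyadic cubes with side in $(e^{-u_j}/2,e^{-u_j}]$. These partitions are nested. For $\bb\in\{0,1\}^m$, let the \emph{cell} $\cC_j(\bb)$ be the set of words of length $m$ whose matrices lie in the same cube as $M_\bb$. We say that $\bb$ is \emph{$j$-branching} if
\[
\#\cC_{j+1}(\bb)\le e^{-\sqrt m}\,\#\cC_j(\bb).
\]

\begin{lem}\label{lem:branch}
At least half of the words in $\{0,1\}^m$ are $j$-branching for some $j\in\cJ_m$.
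\end{lem}

\begin{proof}
Let $j_0$ and $j_1$ be the least indices with $u_{j_0}\ge c_1m$ and $u_{j_1}\ge m^4$. By \eqref{eq:norm}, the number of cells of level $j_0$ is at most
\[
\big(Ct^{-1/2}e^{2\sqrt t\,m+2c_1m}\big)^4\le e^{c_0m/4}.
\]
So all but a proportion $e^{-c_0m/4}$ of the words satisfy $\#\cC_{j_0}(\bb)\ge2^me^{-c_0m/2}$. On the other hand, $\#\cC_{j_1}(\bb)\le2^me^{-c_0m}$ by Lemma~\ref{lem:sep}. Since $j_1-j_0\le C\log m$, each of these words has an index $j_0\le j<j_1$ at which its cell shrinks by a factor of at least $\exp(cm/\log m)\ge e^{\sqrt m}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:blocks}}

Fix $j\in\cJ_m$ and put $W=\eps u_j/2$. Then $1/t\le cm\le W\le m^4$. Since $t$ is small, we also have
\begin{equation}\label{eq:small}
\sqrt m\le\sqrt t\,m\le W/100 .
\end{equation}
For $\bb\in\{0,1\}^m$ and $\bv\in\cW_{\sqrt m}$ with $k(\bv)\le m$, Lemma~\ref{lem:stop} and \eqref{eq:norm} give
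\begin{equation}\label{eq:bv}
\|M_\bb\|\,\|M_\bv\|\le e^{3\sqrt t\,m},\qquad\text{and hence}\qquad D(\bb\bv)\le6\sqrt t\,m .
\end{equation}
The purpose of the short word $\bv$ is to move the zeros of the polynomials $Q$ away from $[0,1]$.

\emph{Step 1: definition of $\cS_{m,j}$.} Let $\cC$ be a cell of level $j$. Call a pair $(\bc,\bc')\in\cC^2$ \emph{far} if $\|M_\bc-M_{\bc'}\|\ge e^{-u_{j+1}}$. For a far pair, \eqref{eq:bv} shows that $\gamma=M_{\bc'}^{-1}M_\bc$ satisfies
\[
e^{-u_{j+1}-3\sqrt t\,m}\le\|\gamma-\Id\|\le1/10 .
\]
Since $\det\gamma=1$, formula \eqref{eq:Q} shows that $Q=Q_{M_\bc,M_{\bc'}}$ has $\|Q\|\ge c\|\gamma-\Id\|$.

Factorising $Q$ over $\mathbb C$ gives
\[
|Q(x)|\ge c\|Q\|\prod_z\min(1,|x-z|)\qquad\text{for }x\in[0,1],
\]
where $z$ runs over the roots of $Q$, with multiplicity. So the set $\{x\in[0,1]:|Q(x)|<e^{-2\sqrt m}\|Q\|\}$ is covered by two intervals of length $Ce^{-\sqrt m}$. By \eqref{eq:dist}, \eqref{eq:coll} and Lemma~\ref{lem:ui}(ii), the words $\bv\in\cW_{\sqrt m}$ for which $g_\bv[0,1]$ meets this set have weight at most $Ct^{-2}e^{-\sqrt m/2}$. For all other $\bv$, we have $q_\bv\ge1$ on $[0,1]$, so \eqref{eq:small} gives
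\begin{equation}\label{eq:nonvanish}
\min_{[0,1]}\big|Q_{M_{\bc\bv},M_{\bc'\bv}}\big|\ge e^{-2\sqrt m}\|Q\|\ge e^{-u_{j+1}-W/2}.
\end{equation}

Call $\bv\in\cW_{\sqrt m}$ \emph{admissible for $\cC$} if $k(\bv)\le m$ and at most $e^{-\sqrt m/4}(\#\cC)^2$ far pairs violate \eqref{eq:nonvanish}. By Markov's inequality and Lemma~\ref{lem:stop}, the admissible words have weight at least $1/2$. Define
\[
\cS_{m,j}=\{\bc\bv:\ \bc\in\{0,1\}^m\text{ is $j$-branching and }\bv\text{ is admissible for }\cC_j(\bc)\}.
\]
This is a prefix-free subset of $\Sigma^+$. Property (a) follows from Lemma~\ref{lem:branch}, and (b) follows from \eqref{eq:bv}.

\emph{Step 2: decomposition into clusters.} Let $\bb\in\{0,1\}^m$, and let $\bv$ be admissible for $\cC_j(\bb)$. Let $\theta_{\bb,\bv}$ be the measure that gives mass $1/\#\cC_j(\bb)$ to $M_{\bb\bv}^{-1}M_{\bc\bv}$ for each $j$-branching word $\bc\in\cC_j(\bb)$. Summing over the $\bb$ in each cell, we find
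\begin{equation}\label{eq:mix}
\nu_{\cS_{m,j}}=\sum_{\bb,\bv}p_{\bb\bv}\,g_{\bb\bv}(\theta_{\bb,\bv}\nu).
\end{equation}

Let $\sigma\in[u_{j+2},u_{j+3}]$, and put $\sigma'=\sigma-\lfloor D(\bb\bv)\rfloor$. By \eqref{eq:small} and \eqref{eq:bv},
\[
u_{j+1}+3W/2\le\sigma'\le u_j+8W .
\]
We check that $\theta_{\bb,\bv}$ is a $(\sigma',10W)$-cluster. For (i),
\[
\|M_{\bb\bv}^{-1}M_{\bc\bv}-\Id\|\le\|M_\bb\|\,\|M_\bv\|^2\,\|M_\bc-M_\bb\|\le e^{W/2-u_j}\le e^{10W-\sigma'}.
\]
For (ii), fix $\bc$. The words $\bc'$ that are not far from $\bc$ lie in at most $5^4$ cells of level $j+1$. The branching words in any one of these cells carry mass at most $e^{-\sqrt m}$. Far pairs that satisfy \eqref{eq:nonvanish} have $\min_{[0,1]}|Q|\ge e^{W-\sigma'}$. So the exceptional pairs have measure at most
\[
5^4e^{-\sqrt m}+e^{-\sqrt m/4}\le\exp(-m^{2/5})\le\exp(-W^{1/10}).
\]

\emph{Step 3: conclusion.} We have $2\cdot10^6\,W=u_j\le\sigma'\le\min(S,W^{3/2})$. So Proposition~\ref{prop:cluster} gives $N_{\sigma'}(\theta_{\bb,\bv}\nu)\le W^{-40A}$. The words $\bb\bv$ in \eqref{eq:mix} form a prefix-free subset of $\Sigma^+$. Split them into at most $W$ classes according to the value of $\lfloor D(\bb\bv)\rfloor$. Applying Lemma~\ref{lem:prop} with $\kappa=e$ and Lemma~\ref{lem:ui}(ii) to each class gives
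\[
N_\sigma(\nu_{\cS_{m,j}})\le W\,t^{-C}\,W^{-40A}\le W^{-39A}\le m^{-35A}.
\]
This is (c). The proofs of Proposition~\ref{prop:blocks} and Theorem~\ref{thm:main} are complete. \qed

\section{Proof of Theorem \ref{thm:decay} on Fourier decay}\label{sec:decay}

Let $t<t_0\le1/100$, so that $\nu\in L^2$. In this section implied constants depend on $t$. We may assume that $d=\frac13\log|\xi|\ge1$.

Let $\cE=\{\ba\in\cW_d:k(\ba)\le2d\}$. By Lemma~\ref{lem:stop}, $1-p(\cE)\lesssim e^{-d}$. Stationarity and Cauchy--Schwarz give
\begin{equation}\label{eq:CS}
|\widehat\nu(\xi)|^2\lesssim e^{-2d}+\|\nu\|_2^2\sum_{\ba,\bb\in\cE}p_\ba p_\bb\Big|\int_0^1e^{-i\xi(g_\ba(y)-g_\bb(y))}\,dy\Big| .
\end{equation}
For $\ba\in\cE$ we have $c_\ba\gtrsim e^{d/2}$, and $q_\ba\lesssim d\,e^{d/2}$ on $[0,1]$. Fix $\ba,\bb\in\cE$ with $\Delta=|\zeta_\ba-\zeta_\bb|>0$, and put $r=q_\bb/q_\ba$. On $[0,1]$,
\[
|r'|=\frac{c_\ba c_\bb\Delta}{q_\ba^2}\gtrsim d^{-2}\Delta,\qquad|g_\ba'-g_\bb'|=\frac{|r^2-1|}{q_\bb^2}\gtrsim d^{-2}e^{-d}|r-1| .
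\]
Let $h>0$. Since $r$ is monotone and $|\xi|=e^{3d}$, outside an interval of length $2h$ we have
\[
|\xi(g_\ba'-g_\bb')|\gtrsim d^{-4}e^{2d}\Delta h .
\]
The function $g_\ba'-g_\bb'$ is rational of bounded degree, so it is monotone on each of boundedly many intervals. Van der Corput's first derivative test, with $h=d^2e^{-d}\Delta^{-1/2}$, bounds the integral in \eqref{eq:CS} by $O(d^2e^{-d}\Delta^{-1/2})$.

By Lemma~\ref{lem:dual}, the pairs with $\Delta\le\rho$ have weight $O(d^2\rho)$ for every $\rho\ge e^{-d}$. We use the trivial bound on the integral when $\Delta\le e^{-d}$, and we sum dyadically over the other pairs. This gives $|\widehat\nu(\xi)|^2\lesssim d^4e^{-d}$, which is Theorem~\ref{thm:decay}. \qed

\begin{thebibliography}{99}

\bibitem{ARHW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures}, arXiv:2306.01275.

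\bibitem{BS} S. Baker and T. Sahlsten, \emph{Spectral gaps and Fourier dimension for self-conformal sets with overlaps}, arXiv:2306.01389.

\bibitem{BPS} B. B\'ar\'any, M. Pollicott and K. Simon, \emph{Stationary measures for projective transformations: the Blackwell and Furstenberg measures}, J. Stat. Phys. 148 (2012), 393--421.

\bibitem{Bourgain12} J. Bourgain, \emph{Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2050, Springer, 2012, 133--141.

\bibitem{Bourgain14} J. Bourgain, \emph{An application of group expansion to the Anderson--Bernoulli model}, Geom. Funct. Anal. 24 (2014), 49--62.

\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017), 744--771.

\bibitem{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017), 715--802.

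\bibitem{Breuillard} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, \emph{On the dimension of Bernoulli convolutions}, Ann. Probab. 47 (2019), 2582--2617.

\bibitem{HS} M. Hochman and B. Solomyak, \emph{On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products}, Invent. Math. 210 (2017), 815--875.

\bibitem{Kaufman} R. Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika 27 (1980), 262--267.

\bibitem{Kittle} S. Kittle, \emph{Absolutely continuous Furstenberg measures}, arXiv:2305.05757.

\bibitem{LPS} G. Leclerc, S. Paukkonen and T. Sahlsten, \emph{Fourier decay in parabolic $C^{1+\alpha}$ systems with overlaps}, arXiv:2505.15468.

\bibitem{LS} F. Lequen and T. Sahlsten, \emph{Quantitative Fourier decay for Patterson--Sullivan measures of dimension larger than $1/2$}, arXiv:2607.18010.

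\bibitem{Lyons} R. Lyons, \emph{Singularity of some random continued fractions}, J. Theoret. Probab. 13 (2000), 535--545.

\bibitem{Mahler} K. Mahler, \emph{An inequality for the discriminant of a polynomial}, Michigan Math. J. 11 (1964), 257--262.

\bibitem{MU} E. Mihailescu and M. Urba\'nski, \emph{Random countable iterated function systems with overlaps and applications}, Adv. Math. 298 (2016), 726--758.

\bibitem{OAI} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint, 2026, github.com/openai/math.

\bibitem{Shmerkin} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014), 946--958.

\bibitem{SSU} K. Simon, B. Solomyak and M. Urba\'nski, \emph{Invariant measures for parabolic IFS with overlaps and random continued fractions}, Trans. Amer. Math. Soc. 353 (2001), 5145--5164.

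\bibitem{Solomyak} B. Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem)}, Ann. of Math. 142 (1995), 611--625.

\bibitem{SU} B. Solomyak and M. Urba\'nski, \emph{$L^q$ densities for measures associated with parabolic IFS with overlaps}, Indiana Univ. Math. J. 50 (2001), 1845--1866.

\bibitem{Varju} P. P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. 32 (2019), 351--397.

\end{thebibliography}

\end{document}
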